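# A self-improving Caccioppoli inequality and sharp gradient integrability for sub-critical $p$-parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For parabolic systems satisfying only $p$-growth and $p$-coercivity, we show that the Caccioppoli inequality remains true when both integrands are raised to a power $s$ near $1$. This holds for every $p>1$. In the sub-critical range $p\le 2N/(N+2)$ it gives $Du\in L^{ps}_{\rm loc}$ as soon as $u\in L^{2s}_{\rm loc}$, and for $p<2N/(N+2)$ the exponent $2s$ is optimal. This removes the structural restrictions and the integrability thresholds from a recent theorem of Bögelein, Duzaar, Gianazza and Liao. At $p=2N/(N+2)$ no extra assumption on $u$ is needed. We also prove their boundedness theorem at its endpoint, and we extend the Acerbi–Mingione gradient estimates to the sub-critical range under the optimal assumption on $u$.

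## 1. Introduction

Let $\Omega\subset\mathbb R^N\times\mathbb R$ be open, $u:\Omega\to\mathbb R^k$, and $p'=p/(p-1)$. Put
$$p_c=\frac{2N}{N+2},\qquad r_*=\frac{N(2-p)}p ,$$
so that $p\le p_c$ if and only if $r_*\ge2$. We write $Q_{R,S}(z_0)=B_R(x_0)\times(t_0-S,t_0+S)$ and $Q_\rho=Q_{\rho,\rho^2}$. The $Q_\rho$ are the balls of the parabolic metric $\max\{|x-x'|,|t-t'|^{1/2}\}$. The average over a set $E$ is $\langle\cdot\rangle_E$. Integrals without a differential are taken in space-time.

### 1.1 The best previous results

Consider
$$\partial_tu-\operatorname{div}\mathbf A(x,t,u,Du)=f-\operatorname{div}(|F|^{p-2}F),\tag{1.1}$$
where $\mathbf A$ is a Carathéodory field and, for some $\mu\in[0,1]$,
$$\mathbf A\cdot\xi\ge C_o(\mu^2+|\xi|^2)^{\frac{p-2}2}|\xi|^2,\qquad |\mathbf A|\le C_1(\mu^2+|\xi|^2)^{\frac{p-2}2}|\xi|.\tag{1.2}$$

For $p>p_c$, Kinnunen and Lewis proved higher integrability of $Du$ for weak solutions [KL1] and for very weak solutions [KL2]; see [KK] for a recent refinement. In the same range, Acerbi and Mingione [AM] proved that $F\in L^{ps}_{\rm loc}$ implies $Du\in L^{ps}_{\rm loc}$ for all $s\ge1$, for the $p$-Laplace system with VMO coefficients. The recent extension [ABDM] also assumes $p>p_c$.

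For $p\le p_c$, Fugazzola [Fu] treated equations under an $L^r$ assumption on $u$. The strongest result for (1.1) known to me is due to Bögelein, Duzaar, Gianazza and Liao. It uses the directional condition
$$\sum_{i=1}^N(\mathbf A_i(x,t,u,\xi)\cdot u)(\xi_i\cdot u)\ge0.\tag{1.3}$$

**Theorem 0** ([BDGL, Theorems 1.1 and 1.3]). *Let $1<p\le p_c$, $r>r_*$ and $q>(N+p)/p$. Let $u\in L^r_{\rm loc}$ be a weak solution of (1.1)–(1.3), with $F\in L^{pq}_{\rm loc}$ and $f\in L^{p'q}_{\rm loc}$.*

*(a) Then $u$ is locally bounded. The interior bound on a cylinder depends only on the structural constants, the geometry, and upper bounds for the norms of $u,F,f$ in these spaces.*

*(b) Suppose also that $\mu=0$ and, if $k>1$, that $\mathbf A$ is independent of $u$. Then $Du\in L^{p(1+\varepsilon)}_{\rm loc}$ for some $\varepsilon=\varepsilon(N,p,C_o,C_1,q,r)>0$.*

Their $\varepsilon$ tends to $0$ as $r\downarrow r_*$ or $q\downarrow(N+p)/p$. They ask whether independence of $u$ is necessary in (b) [BDGL, §1.1], and they leave boundedness for $r=r_*$ open [BDGL, Remark 3.5]. For the scalar model equation with $p=p_c$, boundedness was already known; see [BDGL, Remark 1.6]. Li [Li] has since studied the corresponding questions for doubly nonlinear systems.

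### 1.2 New results

We consider $u,Du,G,f\in L^1_{\rm loc}(\Omega)$ satisfying, in the sense of distributions,
$$\partial_tu-\operatorname{div}G=f.\tag{1.4}$$
We assume that, for constants $0<\nu\le L$ and a measurable $g\ge0$,
$$G\cdot Du\ge\nu|Du|^p-g^p,\qquad |G|\le L|Du|^{p-1}+g^{p-1}\quad\text{a.e.}\tag{1.5}$$
This includes (1.1)–(1.2), with $G=\mathbf A-|F|^{p-2}F$ and $g=C(|F|+\mu)$. We call $u$ a *weak solution* if, locally, $u\in C_tL^2_x$, $|Du|,g\in L^p$ and $f\in L^2$.

**Theorem A.** *Let $1<p<\infty$. There are $\varepsilon_0\in(0,1)$ and $C$, depending only on $N,p,\nu,L$, with the following property. Suppose that (1.4)–(1.5) hold and $Du\in L^{p(1-\varepsilon_0)}_{\rm loc}$. Then for $|s-1|\le\varepsilon_0$ and $Q_{2R,2S}\Subset\Omega$,*
$$\int_{Q_{R,S}}|Du|^{ps}\le C\int_{Q_{2R,2S}}\Big(\frac{|u|^p}{R^p}+\frac{|u|^2}S+g^p+\min\{|Rf|^{p'},S|f|^2\}\Big)^s.\tag{1.6}$$

Any constant vector may be subtracted from $u$ in (1.6). The estimate is of Caccioppoli type rather than reverse Hölder type. It holds on cylinders of every shape and has no scaling deficit.

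In particular, let $p\le p_c$ and let $u$ be a weak solution of (1.1)–(1.2). If $u\in L^r_{\rm loc}$, $F\in L^{pq}_{\rm loc}$ and $f\in L^{2q}_{\rm loc}$ for some $r>2$ and $q>1$, then
$$Du\in L^{ps}_{\rm loc},\qquad s=\min\{1+\varepsilon_0,\ r/2,\ q\}.$$

| | Theorem 0(b) | Theorem A |
|---|---|---|
| Condition (1.3) | required | not required |
| Dependence of $\mathbf A$ on $u$ | excluded if $k>1$ | allowed |
| $u\in L^r$ | $r>N(2-p)/p$ | $r>2$ |
| $F\in L^{pq}$ | $q>(N+p)/p$ | $q>1$ |
| $f$ | $L^{p'q}$ | $L^{2q}$ |
| A priori assumption on $Du$ | $L^p$ | $L^{p(1-\varepsilon_0)}$ |

**Theorem B (endpoints).**

*(i) Let $p=p_c>1$ and $1<s\le1+\varepsilon_0$. Every weak solution of (1.4)–(1.5) with $g\in L^{ps}_{\rm loc}$ and $f\in L^{2s}_{\rm loc}$ satisfies $u\in L^{2s}_{\rm loc}$ and $Du\in L^{ps}_{\rm loc}$.*

*(ii) The local boundedness asserted in Theorem 0(a) also holds for $r=r_*$.*

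Part (i) extends the Kinnunen–Lewis theorem to the critical exponent, for general systems.

For the model system there is no upper restriction on $s$. Write $\mathcal P(\xi)=|\xi|^{p-2}\xi$ and consider
$$\partial_tu-\operatorname{div}\big(a(x,t)\mathcal P(Du)\big)=-\operatorname{div}\mathcal P(F),\qquad \nu\le a\le L.\tag{1.7}$$
Let $\mathfrak m(d)$ be the supremum of $\big\langle|a-\langle a(\cdot,t)\rangle_B|\big\rangle_{B\times I}$ over all cylinders $B\times I\subset\Omega$ that lie in a translate of $Q_d$. We assume that $\mathfrak m(d)\to0$ as $d\to0$. Thus $a$ is VMO in $x$ and only measurable in $t$.

**Theorem C.** *Let $1<p\le p_c$ and $1<s<\infty$, and let $u$ be a weak solution of (1.7). Then*
$$F\in L^{ps}_{\rm loc},\quad u\in L^{\min\{2s,r_*\}}_{\rm loc}\quad\Longrightarrow\quad u\in L^{2s}_{\rm loc},\quad Du\in L^{ps}_{\rm loc}.$$
*For $Q_{2R}\Subset\Omega$ with $R\le1$, and with $C=C(N,k,p,\nu,L,s,\mathfrak m)$,*
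$$\int_{Q_R}|Du|^{ps}\le C\int_{Q_{2R}}\Big(1+\frac{|u|^2}{R^2}+|F|^p\Big)^s.\tag{1.8}$$

**Theorem D (sharpness).** *Consider the scalar equation $\partial_tu=\operatorname{div}\mathcal P(Du)$.*

*(i) Let $1<p<p_c$ and $2\le r<r_*$. There is a weak solution $u\in L^\infty_tL^r_x$ that is not locally bounded and satisfies $Du\notin L^\gamma_{\rm loc}$ for every $\gamma>pr/2$.*

*(ii) Let $1<p\le p_c$. There is a sequence of bounded weak solutions, bounded in $L^\infty_tL^{r_*}_x\cap L^p_tW^{1,p}_x$, such that on a fixed compact set $\|u_j\|_{L^\infty}\to\infty$ and $\|Du_j\|_{L^\gamma}\to\infty$ for all $\gamma>pr_*/2$.*

So for $p<p_c$ the exponent $\min\{2s,r_*\}$ cannot be lowered, for any $s>1$. The case $r=2$ gives weak solutions with no higher integrability at all. Part (ii) shows that the conclusions of Theorem B admit no bound in terms of the endpoint norms alone, which answers a question in [BDGL, §1.2].

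### 1.3 Method and quoted results

The main tool is the cancellation estimate of Lemma 2.2. Its Whitney decomposition and the subsequent integration over levels come from the Lipschitz truncation method [Le, KL2, DSSV]. We apply these ideas once, to the localized solution, and use neither a reverse Hölder inequality nor a Sobolev embedding. This is why $p_c$ plays no role in Theorem A.

Besides textbook facts, we quote only Theorem 0(a), used for Theorems B(ii) and C, and the following result, used for Theorem C.

**Gradient bound** (a special case of [BDGLS, Theorem 1.1]). *Let $p>1$, and let $v$ be a bounded weak solution of $\partial_tv=\operatorname{div}(\bar a(t)\mathcal P(Dv))$ in $Q_{10}$, where $\bar a$ is measurable and $\nu\le\bar a\le L$. Then*
$$\sup_{Q_5}|Dv|\le C(N,k,p,\nu,L)\big(\operatorname{osc}v+(\operatorname{osc}v)^{2/p}\big).\tag{1.9}$$

We also use the standard *iteration lemma* [Gi, Lemma 6.1]. If $Z\ge0$ is bounded on $[1,2]$ and $Z(\sigma)\le\frac12Z(\tau)+M(\tau-\sigma)^{-\beta}$ for all $1\le\sigma<\tau\le2$, then $Z(1)\le C(\beta)M$.

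## 2. A cancellation estimate

We begin with the usual parabolic Poincaré inequality.

**Lemma 2.1.** *If $\partial_tw=\operatorname{div}\Gamma+\phi$ in $Q=Q_\rho$, with $w,Dw,\Gamma,\phi\in L^1(Q)$, then*
$$\big\langle|w-\langle w\rangle_Q|\big\rangle_Q\le C(N)\,\rho\,\big\langle|Dw|+|\Gamma|+\rho|\phi|\big\rangle_Q .$$

*Proof.* Take $\chi\in C_c^\infty(B_\rho)$ with $\int\chi\,dx=1$ and $|\chi|+\rho|D\chi|\le C\rho^{-N}$. Let $\bar w(t)=\int w\chi\,dx$. Poincaré's inequality on time slices gives $\langle|w-\bar w|\rangle_Q\le C\rho\langle|Dw|\rangle_Q$. The equation gives $\operatorname{osc}\bar w\le\int_Q(|\Gamma||D\chi|+|\phi||\chi|)$. The claim follows from these two bounds. ∎

Put $\theta=\max\{1,p-1\}$, so that $p/2\le\theta<p$.

**Lemma 2.2.** *Let $R,S>0$, and let $0\le h\in L^\theta(\mathbb R^{N+1})$ have compact support. Suppose that $\partial_tw=\operatorname{div}\Gamma+\phi$ in $\mathbb R^{N+1}$ and*
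$$\begin{gathered}|Dw|\le h,\qquad|\Gamma|\le h^{p-1},\\ |w|\le\min\{Rh,\ S^{1/2}h^{p/2}\},\qquad|\phi|\le R^{-1}h^{p-1}+S^{-1/2}h^{p/2}.\end{gathered}\tag{2.1}$$
*Put $J=\Gamma\cdot Dw-\phi\cdot w$, so that $|J|\le3h^p$. Then for almost every $\lambda>0$,*
$$\Big|\int_{\{h\le\lambda\}}J\Big|\le C(N)\,\lambda^{p-\theta}\int_{\{h>\lambda/2\}}h^\theta.\tag{2.2}$$

*Proof.* **Step 1: reductions.** Convolve $w,\Gamma,\phi$ with a non-negative space-time mollifier $\eta_\epsilon$, and put $h_\epsilon=(h^\theta*\eta_\epsilon)^{1/\theta}$. The equation is preserved. So is (2.1), by Jensen's inequality, since the exponents $1$, $p-1$, $p/2$ are at most $\theta$.

Let $J_\epsilon$ be formed from the mollified functions. Then $J_\epsilon\to J$ and $h_\epsilon\to h$ a.e., and $h_\epsilon^\theta\to h^\theta$ in $L^1$. The functions $J_\epsilon\mathbf 1_{\{h_\epsilon\le\lambda\}}$ are bounded by $3\lambda^p$ and supported in a fixed compact set. Hence (2.2) passes to the limit whenever $\{h=\lambda\}$ and $\{h=\lambda/2\}$ are null sets. It therefore suffices to prove (2.2), for every $\lambda$, when $w,\Gamma,\phi$ are smooth and $h$ is continuous.

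Next replace $w,\Gamma,\phi,h$ by $\lambda^{-1}w$, $\lambda^{1-p}\Gamma$, $\lambda^{1-p}\phi$, $\lambda^{-1}h$, all evaluated at $(x,\lambda^{2-p}t)$. The equation is preserved, and (2.1) holds with $\lambda^{p-2}S$ in place of $S$. So we may assume $\lambda=1$.

**Step 2: Whitney decomposition.** Let $O$ be the union of all cylinders $Q=Q_\rho(z)$ with $\langle h^\theta\rangle_Q>1$. It is open and bounded, and $h\le1$ outside $O$. Each such $Q$ satisfies $\langle h^\theta\mathbf 1_{\{h>1/2\}}\rangle_Q>1/2$. Vitali's covering lemma gives
$$|O|\le C\int_{\{h>1/2\}}h^\theta.\tag{2.3}$$

Take a Whitney covering of $O$ in the parabolic metric by cylinders $Q_i=Q_{\rho_i}(z_i)$, where $\rho_i=\frac14\operatorname{dist}(z_i,O^c)$. Each $Q_i$ meets at most $C(N)$ of the others, and $\rho_i\le2\rho_j$ whenever $Q_i\cap Q_j\ne\emptyset$. There are $\psi_i\in C_c^\infty(Q_i)$ with
$$\psi_i\ge0,\qquad\sum_i\psi_i=\mathbf 1_O,\qquad\rho_i|D\psi_i|+\rho_i^2|\partial_t\psi_i|\le C.$$

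The cylinder $Q_j^*=Q_{5\rho_j}(z_j)$ contains every $Q_i$ that meets $Q_j$. It is not contained in $O$, so $\langle h^\theta\rangle_{Q_j^*}\le1$. Put $m=\min\{R,S^{1/2}\}$. By (2.1) and Jensen's inequality,
$$\langle|Dw|\rangle_{Q_j^*}\le1,\quad\langle|\Gamma|\rangle_{Q_j^*}\le1,\quad\langle|w|\rangle_{Q_j^*}\le m,\quad\langle|\phi|\rangle_{Q_j^*}\le2/m.\tag{2.4}$$
The mean oscillation of $w$ on $Q_j^*$ is therefore at most $C\rho_j$. For $\rho_j\le m$ this follows from Lemma 2.1, and for $\rho_j>m$ from the third bound in (2.4). With $a_j=\langle w\rangle_{Q_j}$ we obtain
$$|a_j|\le Cm,\qquad\langle|w-a_j|\rangle_{Q_j}\le C\rho_j,\qquad|a_i-a_j|\le C\rho_j\ \text{ if }Q_i\cap Q_j\ne\emptyset.\tag{2.5}$$

**Step 3: cancellation.** Testing the equation with $(w-a_i)\psi_i$ gives $\int J\psi_i=\int T_i$, where
$$T_i=\tfrac12|w-a_i|^2\partial_t\psi_i-\Gamma\cdot\big((w-a_i)\otimes D\psi_i\big)-\phi\cdot a_i\,\psi_i .$$
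Since $w$ is smooth and the radii are bounded, $|w-a_i|\le C_w\rho_i$ on $Q_i$. Thus the $T_i$ are uniformly bounded, $\sum_i\int|T_i|<\infty$, and $\int_OJ=\int_O\sum_iT_i$.

On $Q_j$ we have $\sum_i\partial_t\psi_i=0$ and $\sum_iD\psi_i=0$. Hence the terms quadratic in $w$ cancel there:
$$\sum_iT_i=\sum_i\Big[\tfrac12(a_j-a_i)\cdot(2w-a_i-a_j)\,\partial_t\psi_i-\Gamma\cdot\big((a_j-a_i)\otimes D\psi_i\big)-\phi\cdot a_i\,\psi_i\Big].$$
By (2.5), the modulus of this sum is at most $C(1+|w-a_j|/\rho_j+|\Gamma|+m|\phi|)$. By (2.4) and (2.5), the integral of this bound over $Q_j$ is at most $C|Q_j|$. Summing over $j$ gives $|\int_OJ|\le C|O|$.

Testing the equation with $w$ gives $\int_{\mathbb R^{N+1}}J=0$. Since $O^c\subset\{h\le1\}$,
$$\Big|\int_{\{h\le1\}}J\Big|=\Big|\int_{O\cap\{h\le1\}}J-\int_OJ\Big|\le C|O|.$$
Now apply (2.3). ∎

## 3. Proof of Theorem A

Let $0<\delta\le\frac12(p-\theta)=\frac12\min\{1,p-1\}$, to be fixed below. Put $\varepsilon_0=\delta/p$ and $\alpha=p(s-1)\in[-\delta,\delta]$. For $K\ge1$ and $y>0$ define
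$$\omega(y)=\min\{y^\alpha,Ky^{-\delta}\},\qquad\Phi(y)=y^p\omega(y),\qquad\Phi(0)=0 .$$
Then $|y\omega'(y)|\le\delta\omega(y)$. Consequently $y^\delta\omega(y)$ and $\Phi(y)/y$ are non-decreasing, and $\Phi(My)\le M^{p+1}\Phi(y)$ for $M\ge1$. In this section $c$ and $C$ do not depend on $\delta$, $s$ or $K$.

**Step 1: a weighted form of Lemma 2.2.** Suppose in that lemma that $h\in L^{p-\delta}$. We have $\omega(y)=-\int_y^\infty\omega'(\lambda)\,d\lambda$ and $\int_y^\infty|\omega'(\lambda)|\,d\lambda\le Ky^{-\delta}$. So Fubini's theorem applies, and
$$\begin{aligned}\Big|\int_{\{h>0\}}J\,\omega(h)\Big|&\le\int_0^\infty|\omega'(\lambda)|\,\Big|\int_{\{h\le\lambda\}}J\Big|\,d\lambda\\&\le C\delta\int h^\theta\Big(\int_0^{2h}\lambda^{p-\theta-1}\omega(\lambda)\,d\lambda\Big)\le C\delta\int\Phi(h).\end{aligned}\tag{3.1}$$
The last step uses $\omega(\lambda)\le(2h/\lambda)^\delta\omega(2h)$ for $\lambda\le2h$, together with $p-\theta-\delta\ge\frac12(p-\theta)$.

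**Step 2: localization.** Write $U_\sigma=Q_{\sigma R,\sigma S}$, and let $b^p$ denote the expression in parentheses in (1.6). We may assume that $b\in L^{ps}(U_2)$, and then $b\in L^{p-\delta}(U_2)$.

Fix $1\le\sigma<\tau\le2$. Put $R_1=(\tau-\sigma)R$ and $S_1=(\tau-\sigma)S$, and define $b_1$ like $b$, with $R_1,S_1$ in place of $R,S$. Then $g\le b_1\le b/(\tau-\sigma)$, and
$$|u|\le\min\{R_1b_1,\ S_1^{1/2}b_1^{p/2}\},\qquad|f|\le R_1^{-1}b_1^{p-1}+S_1^{-1/2}b_1^{p/2}.\tag{3.2}$$

Choose $\zeta\in C_c^\infty(U_\tau;[0,1])$ with $\zeta=1$ on $U_\sigma$, $|D\zeta|\le2/R_1$ and $|\partial_t\zeta|\le2/S_1$. Set
$$w=\zeta u,\quad\Gamma=\zeta G,\quad\phi=\zeta f-G\,D\zeta+u\,\partial_t\zeta,\quad h=c_1(|Du|+b_1)\mathbf 1_{U_\tau}.$$
Then $\partial_tw=\operatorname{div}\Gamma+\phi$ and $h\in L^{p-\delta}$. By (1.5) and (3.2), the bounds (2.1) hold with $R_1,S_1$ if $c_1=c_1(p,L)\ge1$ is large enough. Moreover,
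$$J=\zeta^2G\cdot Du+2\zeta\,G\cdot(u\otimes D\zeta)-\zeta^2f\cdot u-\zeta\,\partial_t\zeta\,|u|^2\ \ge\ \nu\zeta^2|Du|^p-Ch^{p-1}b_1 .$$
Since $h^p\le C(|Du|^p+h^{p-1}b_1)$, it follows that $J\ge c\,h^p\mathbf 1_{U_\sigma}-Ch^{p-1}b_1$. Multiply by $\omega(h)$ and use (3.1):
$$\int_{U_\sigma}\Phi(h)\le C\delta\int_{U_\tau}\Phi(h)+C\int_{\{h>0\}}b_1\frac{\Phi(h)}h .$$

**Step 3: absorption.** Considering the cases $b_1\le\delta h$ and $b_1>\delta h$, we find
$$b_1\Phi(h)/h\le\delta\Phi(h)+\delta\Phi(b_1/\delta).$$
On $U_\tau$ we also have $\Phi(|Du|)\le\Phi(h)\le C\Phi(|Du|)+C\Phi(b_1)$. So $Z(\sigma)=\int_{U_\sigma}\Phi(|Du|)$ satisfies
$$Z(\sigma)\le C_*\delta\,Z(\tau)+\frac{C\delta^{-p}}{(\tau-\sigma)^{p+1}}\int_{U_2}b^{ps},\qquad C_*=C_*(N,p,\nu,L).$$

Fix $\delta$ so that $C_*\delta\le\frac12$ and, for later use, $\varepsilon_0\le\nu/(4L)$. Since $Z(2)\le K\int_{U_2}|Du|^{p-\delta}<\infty$, the iteration lemma gives $Z(1)\le C\int_{U_2}b^{ps}$. Letting $K\to\infty$ proves (1.6), by monotone convergence. ∎

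## 4. The endpoint: proof of Theorem B

For (1.1), condition (1.3) and the choice $g\ge|F|$ imply
$$\sum_i(G_i\cdot u)(D_iu\cdot u)\ge-g^{p-1}|Du||u|^2.\tag{4.1}$$
The following Moser-type energy estimate is standard; compare [BDGL, Lemma 3.1]. For slowly varying weights it does not require (4.1). Put $e=g^{p/2}+|f|$.

**Lemma 4.1.** *Let $u$ be a weak solution of (1.4)–(1.5). Let $\omega\ge0$ be bounded and continuous on $[0,\infty)$ and piecewise $C^1$ on $(0,\infty)$, with $0\le y\omega'(y)\le\beta\omega(y)$. Put $\Psi(y)=y^2\omega(y)$. Assume either that $\beta\le\nu/(2L)$ or that (4.1) holds.*

*Let $U=B\times(t_1,t_2)\Subset\Omega$, and let $\zeta:\overline U\to[0,1]$ be Lipschitz and vanish near the lateral boundary. Then, with $C=C(p,\nu,L,\beta)$,*
$$\begin{aligned}&\sup_{t_1<t<t_2}\int_B\zeta^p\Psi(|u|)\,dx+\int_U\zeta^p|Du|^p\omega(|u|)\le C\int_{B\times\{t_1\}}\zeta^p\Psi(|u|)\,dx\\&\qquad+C\int_U\Big[|D\zeta|^p|u|^p\omega(|u|)+(|\partial_t\zeta|+\zeta^p)\Psi(|u|)+\Psi(e)\Big].\end{aligned}$$

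*Proof.* The map $u\mapsto\omega(|u|)u$ is Lipschitz. It is the gradient of $W(|u|)$, where $W(y)=\int_0^y\lambda\,\omega(\lambda)\,d\lambda$ satisfies $\Psi/(2+\beta)\le W\le\Psi/2$. After the usual mollification in time we may therefore test with $\zeta^p\omega(|u|)u$. The time term is $\zeta^p\partial_tW(|u|)$. The principal part is $\zeta^p$ times
$$\omega(|u|)\,G\cdot Du+\frac{\omega'(|u|)}{|u|}\sum_i(G_i\cdot u)(D_iu\cdot u).$$
Under either hypothesis, this is at least $\omega(|u|)\big(\frac\nu2|Du|^p-g^p-\beta g^{p-1}|Du|\big)$.

Apply Young's inequality to $\beta g^{p-1}|Du|$ and to the cut-off term $p\zeta^{p-1}|G||u||D\zeta|$. Finally, the cases $e\le|u|$ and $e>|u|$ give $(g^p+|f||u|)\,\omega(|u|)\le2\Psi(|u|)+2\Psi(e)$. ∎

The next proof uses the smallness of the tail of a critical norm, in the spirit of Brezis and Kato [BK].

**Proposition 4.2.** *Let $1<p\le p_c$ and $r>r_*$. Let $u\in L^{r_*}_{\rm loc}$ be a weak solution of (1.4)–(1.5), with $e\in L^r_{\rm loc}$. Assume either that $r-2\le\nu/(2L)$ or that (4.1) holds. Then $u\in L^r_{\rm loc}$.*

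*Proof.* Put $\delta=r-r_*$ and $\kappa=p/N<1$, so that $\kappa r_*=2-p$. Fix $Q_{2\rho}\Subset\Omega$. For $K\ge1$ and $\sigma\in[1,2]$ let
$$\omega_K(y)=y^{r_*-2}\min\{y/K,1\}^\delta,$$
$$Y(\sigma,K)=K^{-\delta}+\int_{Q_{\sigma\rho}}|u|^2\omega_K(|u|),\qquad T(\sigma,K)=\int_{Q_{\sigma\rho}\cap\{|u|>K\}}|u|^{r_*}.$$
Then $T\le Y$, and $Y(2,K)\to0$ as $K\to\infty$ by dominated convergence. Constants below may depend on $\rho$ and $\|e\|_{L^r(Q_{2\rho})}$, but not on $K$.

**Step 1: a superlinear inequality.** Let $1\le\sigma<\tau\le2$, and let $\zeta$ be a standard cut-off between $Q_{\sigma\rho}$ and $Q_{\tau\rho}$. Apply Lemma 4.1 with the weight $\omega_K(\min\{y,\ell\})$ and $\beta=r-2$, and let $\ell\to\infty$. Note that $y^p\omega_K(y)\le y^2\omega_K(y)+K^{-\delta}$ and $e^2\omega_K(e)\le K^{-\delta}e^r$. With $V=\zeta|u|\,\omega_K(|u|)^{1/p}$ we obtain
$$\sup_t\int\zeta^p|u|^2\omega_K(|u|)\,dx+\int|DV|^p\le C(\tau-\sigma)^{-2}\,Y(\tau,K).$$

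On $Q_{\sigma\rho}\cap\{|u|>K\}$ we have $|u|^{r_*}=V^p\big(\zeta^p|u|^2\omega_K(|u|)\big)^\kappa$. On each time slice apply Hölder's inequality with exponents $N/(N-p)$ and $N/p$, and then Sobolev's inequality. This gives
$$T(\sigma,K)\le C(\tau-\sigma)^{-4}\,Y(\tau,K)^{1+\kappa}.\tag{4.2}$$
Splitting the integral at $|u|=K$ gives, for $K'\ge K$,
$$Y(\sigma,K')\le T(\sigma,K)+(K/K')^\delta\,Y(\sigma,K).\tag{4.3}$$

**Step 2: a first gain.** For $y_0\in(0,1)$ put
$$\sigma_n=\tfrac32+2^{-n-1},\qquad y_{n+1}=y_n^{1+\kappa/2},\qquad K_n=K_0(y_0/y_n)^{2/\delta}.$$
Then $(K_n/K_{n+1})^\delta=y_n^\kappa$. If $Y(\sigma_n,K_n)\le y_n$, then (4.2) and (4.3) give $Y(\sigma_{n+1},K_{n+1})\le C16^ny_n^{1+\kappa}$.

Choose $y_0$ so small that $C16^ny_n^{\kappa/2}\le1$ for all $n$. Then choose $K_0$ with $Y(2,K_0)\le y_0$. By induction, $Y(\sigma_n,K_n)\le y_n$ for all $n$. For $K_n\le K<K_{n+1}$ it follows that
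$$T(\tfrac32,K)\le y_n\le y_{n+1}^{1/2}\le(K_0/K)^{\delta/4}.$$
Since the cylinder was arbitrary, $u\in L^{r_*+\delta/8}_{\rm loc}$.

**Step 3: bootstrap.** Suppose $u\in L^{r_*+\gamma}_{\rm loc}$ with $0<\gamma\le\delta$. Then $Y(2,K)=O(K^{-\gamma})$, so $T(1,K)=O(K^{-\gamma(1+\kappa)})$ by (4.2). Hence $u\in L^{r_*+\gamma(1+\kappa/2)}_{\rm loc}$. Finitely many repetitions give $u\in L^r_{\rm loc}$. ∎

**Proof of Theorem B.** (i) Here $r_*=2$. Take $r=2s$, so that $r-2\le2\varepsilon_0\le\nu/(2L)$. Proposition 4.2 gives $u\in L^{2s}_{\rm loc}$, and Theorem A then gives $Du\in L^{ps}_{\rm loc}$.

(ii) Here (4.1) holds, $2q>r_*$, and $e\in L^{2q}_{\rm loc}$ because $p'>2$. Proposition 4.2 gives $u\in L^{2q}_{\rm loc}$, so Theorem 0(a) applies with $r=2q$. ∎

## 5. Proof of Theorem C

System (1.7) satisfies (1.3). If $2s>r_*$, Proposition 4.2 therefore gives $u\in L^{2s}_{\rm loc}$. It remains to prove (1.8) when its right side is finite.

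For $R\le1$, the scaling $u\mapsto u(Rx,R^2t)/R$ does not increase $\mathfrak m$, so we take $R=1$. Put
$$H=|u|^2+|F|^p,\qquad q=N+1>(N+p)/p.$$
Lemma 4.1 with $\omega\equiv1$ gives the Caccioppoli inequality
$$\int_{Q_\sigma}|Du|^p\le\frac C{(\tau-\sigma)^2}\int_{Q_\tau}(H+H^{p/2})\qquad(1\le\sigma<\tau\le4,\ Q_\tau\Subset\Omega).\tag{5.1}$$

### 5.1 Comparison problems

Let $U=B\times(t_1,t_2)\Subset\Omega$, $\nu\le\tilde a\le L$, $\tilde F\in L^p(U)$ and $v_0\in L^2(B)$. There is a weak solution $v\in C([t_1,t_2];L^2(B))$ of (1.7), with $\tilde a,\tilde F$ in place of $a,F$, such that $v(t_1)=v_0$ and $u-v\in L^p(t_1,t_2;W^{1,p}_0(B))$. This is the theory of monotone operators [Lio, Chapter 2], applied to the problem for $u-v$ in the space $W_0^{1,p}\cap L^2$.

Put $\mathcal D=(\mathcal P(Du)-\mathcal P(Dv))\cdot(Du-Dv)$. Testing the difference of the two systems with $u-v$ gives
$$\nu\int_U\mathcal D\le\frac12\int_B|u(t_1)-v_0|^2dx+\int_U\Big(|\mathcal P(F)-\mathcal P(\tilde F)|+|a-\tilde a||Du|^{p-1}\Big)|Du-Dv|.\tag{5.2}$$
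Since $\mathcal D\ge(|Du|^{p-1}-|Dv|^{p-1})(|Du|-|Dv|)$, we have
$$|Du|^p\le C\mathcal D\ \text{ where }|Du|\ge2|Dv|,\qquad|Du-Dv|^p\le C(\mathcal D+|Du|^p)\ \text{ in }U.\tag{5.3}$$

### 5.2 A level set estimate

The next lemma follows the covering scheme of [AM]. As in [BDGL], the stopping quantity includes the oscillation of $u$.

**Lemma 5.1.** *There are $\Lambda\ge1$ and $c\in(0,1)$, depending only on $N,k,p,\nu,L$, such that for each $\eta>0$ there is $\gamma\in(0,1)$ with the following property. If $u$ is a weak solution of (1.7), $Q_4\Subset\Omega$, $H\in L^q(Q_4)$ and $\mathfrak m(4)\le\gamma$, then*
$$\int_{Q_1\cap\{|Du|>\Lambda\}}|Du|^p\le\eta\int_{Q_4\cap\{|Du|>c\}}|Du|^p+\frac1\gamma\int_{Q_4\cap\{H>\gamma\}}H^q.\tag{5.4}$$

*Proof.* We will choose $M\ge1$ depending on $\eta$, and then $\gamma$. The constants $C,\Lambda,c$ depend on neither. For $z\in Q_1$ and $0<\rho\le1$ put
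$$\mathcal E(z,\rho)=\Big\langle|Du|^p+M|F|^{pq}+\rho^{-2q}\big|u-\langle u\rangle_{Q_\rho(z)}\big|^{2q}\Big\rangle_{Q_\rho(z)}.$$
Let $I=\int_{Q_4}H^q$. By (5.1) there is $\gamma_1=\gamma_1(M)>0$ such that $I\le\gamma_1$ implies $\mathcal E(z,\rho)<1$ for all $z\in Q_1$ and $\rho\in[\frac1{20},1]$.

If $I>\gamma_1$ and $\gamma^q|Q_4|\le\gamma_1/2$, then (5.1) gives
$$\int_{Q_1}|Du|^p\le C(1+I)\le2C(1+\gamma_1^{-1})\int_{Q_4\cap\{H>\gamma\}}H^q .$$
This implies (5.4) for small $\gamma$.

Now suppose $I\le\gamma_1$. For almost every $z\in Q_1$ with $|Du(z)|>1$ there is a largest radius $\rho_z<\frac1{20}$ with $\mathcal E(z,\rho_z)=1$. Vitali's lemma selects disjoint cylinders $Q_{\rho_z}(z)$ whose fivefold enlargements cover these points.

Fix one of the selected cylinders and rescale it parabolically to $Q_1$. Subtract from $u$ its mean over $Q_{20}$. Keeping the notation, we have
$$\mathcal E(0,1)=1,\qquad\big\langle|Du|^p+M|F|^{pq}+|u|^{2q}\big\rangle_{Q_{20}}\le1 .$$
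Theorem 0(a), with $r=2q$, and Theorem A give
$$\sup_{Q_{10}}|u|\le C_2,\qquad\int_{Q_{10}}|Du|^{p(1+\varepsilon_0)}\le C.\tag{5.5}$$

*A lower bound.* Let $X=\langle|Du|^p+M|F|^{pq}\rangle_{Q_1}\le1$. By (5.5) and Lemma 2.1,
$$1-X\le C\big\langle|u-\langle u\rangle_{Q_1}|\big\rangle_{Q_1}\le C\big\langle|Du|+|Du|^{p-1}+|F|^{p-1}\big\rangle_{Q_1}\le CX^{\frac{p-1}{pq}}.$$
Thus $X\ge3c^p$ for a structural constant $c\in(0,1)$, and so
$$c^p|Q_1|\le\int_{Q_1\cap\{|Du|>c\}}|Du|^p+M\int_{Q_1\cap\{M|F|^{pq}>c^p\}}|F|^{pq}.\tag{5.6}$$

*An upper bound.* Let $v$ be the comparison solution on $Q_{10}$ with $\tilde a(t)=\langle a(\cdot,t)\rangle_{B_{10}}$, $\tilde F=0$, and the same initial value as $u$. Testing the $j$-th equation with $(\pm v^j-C_2)_+$ shows that $|v^j|\le C_2$. By (1.9), $|Dv|\le\Lambda/2$ on $Q_5$ for a structural constant $\Lambda\ge1$.

Let $\vartheta$ be the $L^{p'}(Q_{10})$ norm of $|F|^{p-1}+|a-\tilde a||Du|^{p-1}$. By Hölder's inequality and (5.5),
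$$\vartheta^{p'}\le C\big(M^{-1/q}+\gamma^{\varepsilon_0/(1+\varepsilon_0)}\big).$$
From (5.2) and (5.3) we get $\int_{Q_{10}}\mathcal D\le C\vartheta(1+\int_{Q_{10}}\mathcal D)^{1/p}$. Since $\vartheta\le C$, this gives $\int_{Q_{10}}\mathcal D\le C\vartheta$. By (5.3),
$$\int_{Q_5\cap\{|Du|>\Lambda\}}|Du|^p\le C\vartheta .$$

Hence this integral is at most $C\vartheta$ times the right side of (5.6). Scale back and sum over the disjoint cylinders. Choose $M$ large and then $\gamma$ small, so that $C\vartheta\le\min\{\eta,1\}$, $M\le1/\gamma$ and $\gamma^q\le c^p/M$. This proves (5.4). ∎

### 5.3 The case $s>q$

For $s>1$ put $\alpha=p(s-1)$, and for $K>1$ let
$$Z(U)=\int_U|Du|^p\min\{|Du|,K\}^\alpha.$$
This is finite for $U\Subset\Omega$. By the iteration lemma and monotone convergence, (1.8) follows once we show, with $C$ independent of $K$, that
$$Z(Q_\sigma)\le\tfrac12Z(Q_\tau)+\frac C{(\tau-\sigma)^{2s}}\int_{Q_2}(1+H)^s\qquad(1\le\sigma<\tau\le2).\tag{5.7}$$

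Let $s>q$. Given $\eta$, take $\gamma$ from Lemma 5.1 and choose $d_0\le\frac18$ with $\mathfrak m(4d_0)\le\gamma$. Put $d=d_0(\tau-\sigma)$. For $\lambda\ge1$ put $\rho=\lambda^{(p-2)/2}d\le d$.

Cover $Q_\sigma$ by cylinders $Q_{\rho,d^2}(z_j)$ with $z_j\in Q_\sigma$, such that the cylinders $Q_{4\rho,16d^2}(z_j)\subset Q_\tau$ have overlap at most $C(N)$. The function
$$(\lambda\rho)^{-1}u(x_j+\rho x,\ t_j+d^2t)$$
solves (1.7) with the rescaled coefficient and the datum $F/\lambda$. Its gradient is $Du/\lambda$, and its function $H$ is at most $\lambda^{-p}\hat H$, where $\hat H=H/d^2$. Apply Lemma 5.1 and sum over $j$:
$$\int_{Q_\sigma\cap\{|Du|>\Lambda\lambda\}}|Du|^p\le C\eta\int_{Q_\tau\cap\{|Du|>c\lambda\}}|Du|^p+\frac C\gamma\lambda^{p-pq}\int_{Q_\tau\cap\{\hat H>\gamma\lambda^p\}}\hat H^q .$$
Multiply by $\alpha\lambda^{\alpha-1}$ and integrate over $1<\lambda<K$. Since $s>q$, Fubini's theorem gives
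$$\Lambda^{-\alpha}Z(Q_\sigma)-\int_{Q_\sigma}|Du|^p\le C\eta\,c^{-\alpha}Z(Q_\tau)+C(\gamma,s)\int_{Q_\tau}\hat H^s .$$
Choose $\eta$ with $C\eta(\Lambda/c)^\alpha\le\frac12$ and use (5.1). This proves (5.7), and hence (1.8), for $s>q$.

### 5.4 The case $1<s\le q$

We split the data as in the Marcinkiewicz interpolation theorem. Put $\bar s=q+1$. We claim that for every $\eta>0$, and every weak solution with $Q_4\Subset\Omega$,
$$Z(Q_1)\le\eta Z(Q_4)+C_\eta\int_{Q_4}(1+H)^s.\tag{5.8}$$
This suffices. Indeed, put $d=(\tau-\sigma)/8$ and cover $Q_\sigma$ by cylinders $Q_d(z_j)$ such that the $Q_{4d}(z_j)\subset Q_\tau$ have bounded overlap. Applying (5.8) to $u(x_j+dx,t_j+d^2t)/d$ and summing gives (5.7), if $\eta$ is small.

To prove (5.8), choose $t_1\in(-16,-9)$ such that $u_0=u(\cdot,t_1)$ satisfies $\int_{B_4}|u_0|^{2s}dx\le\int_{Q_4}|u|^{2s}$. For $\lambda\ge1$ let $v$ be the comparison solution on $U=B_4\times(t_1,16)$ with
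$$\tilde a=a,\qquad\tilde F=F\,\mathbf 1_{\{|F|\le\lambda\}},\qquad v_0=u_0\mathbf 1_{\{|u_0|^2\le\lambda^p\}}.$$
By (5.2), (5.3) and Young's inequality,
$$\int_U\mathcal D\le C\int_{B_4\cap\{|u_0|^2>\lambda^p\}}|u_0|^2dx+C\int_{U\cap\{|F|>\lambda\}}\big(|F|^p+|F|^{p-1}|Du|\big).\tag{5.9}$$

Next we bound $v$ independently of its lateral values, using a high power of a cut-off as in [HP]. Let $\chi\in C_c^\infty(B_4;[0,1])$ equal $1$ on $B_2$. Put $\zeta=\chi^m$ with $m=2\bar s/(2-p)$, and let $\omega(y)=\min\{y,\ell\}^{2\bar s-2}$. Considering the cases $\chi^p|v|^{2-p}\ge1$ and $\chi^p|v|^{2-p}<1$, we find
$$|D\zeta|^p|v|^p\omega(|v|)\le C\chi^{mp-p}|v|^p\omega(|v|)\le C\zeta^p|v|^2\omega(|v|)+C.$$
Lemma 4.1 applies to $v$ down to time $t_1$, by continuity in $L^2$. Gronwall's inequality and the limit $\ell\to\infty$ give
$$\int_{Q_2}|v|^{2\bar s}\le C\,\Theta(\lambda),\qquad\Theta(\lambda):=1+\int_{B_4}|v_0|^{2\bar s}dx+\int_U|\tilde F|^{p\bar s}.$$
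Since $\bar s>q$, Section 5.3 yields $\int_{Q_1}|Dv|^{p\bar s}\le C\Theta(\lambda)$.

Where $|Du|>2\lambda$, either $|Du|\ge2|Dv|$ or $|Dv|>|Du|/2>\lambda$. Hence, by (5.3),
$$\int_{Q_1\cap\{|Du|>2\lambda\}}|Du|^p\le C\int_U\mathcal D+C\lambda^{p-p\bar s}\Theta(\lambda).$$
Insert (5.9), multiply by $\alpha\lambda^{\alpha-1}$ and integrate over $1<\lambda<K$. Since $1<s<\bar s$, Fubini's theorem and (5.1) give
$$Z(Q_1)\le C\int_{Q_4}(1+H)^s+C\int_{B_4}|u_0|^{2s}dx+C\int_{Q_4}|F|^{p-1}|Du|\min\{|F|,K\}^\alpha .$$
For $0<\epsilon\le1$, split the last integral according to whether $|F|\le\epsilon|Du|$. It is then at most $\epsilon^{p-1}Z(Q_4)+\epsilon^{-1}\int_{Q_4}|F|^{ps}$. Taking $\epsilon$ small and recalling the choice of $t_1$ proves (5.8). This completes the proof of Theorem C. ∎

## 6. Proof of Theorem D

We use standard facts about the scalar equation on a bounded domain with zero lateral values; see [Lio, Chapter 2] and [DiB]. For each initial value in $L^2$ there is a unique weak solution, which lies in $C([0,\infty);L^2)\cap L^p(0,\infty;W^{1,p}_0)$ and satisfies the energy identity. The comparison principle holds, and the $L^r$ norms, $1\le r\le\infty$, do not increase in time.

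Let $W$ be the solution on $B_1$ with initial value $1$. By continuity in $L^2$ there is $T>0$ such that
$$|\{W(\cdot,t)>\tfrac12\}|\ge\tfrac12|B_1|\qquad(0\le t\le T).$$
For $h>0$ put $\rho=h^{-(2-p)/p}$, so that $\rho^N=h^{-r_*}$ and $h/\rho=h^{2/p}$. Then $hW((x-x_0)/\rho,t)$ is a solution on $B_\rho(x_0)$.

Let $n\ge1$ be an integer with $n\rho\le\frac12$, and divide $(0,1)^N$ into $n^N$ equal cubes. Let $\Sigma(h,n)$ be the union of the balls of radius $\rho$ about their centres. Its measure is $|B_1|n^Nh^{-r_*}$.

**Claim.** *Let $u$ be the solution on $(-1,2)^N$ with initial value $u_0\in L^2$. Suppose that $u_0\ge h\mathbf 1_{\Sigma(h,n)}$ and $h\ge8\|u_0\|_{L^1}$. Then for $1\le\gamma<N$ and almost every $t\in(0,T)$,*
$$\operatorname*{ess\,sup}_{(0,1)^N}u(\cdot,t)\ge\frac h2,\qquad\int_{(0,1)^N}|Du(x,t)|^\gamma dx\ge c(N,\gamma)\,h^{2\gamma/p}\,|\Sigma(h,n)|.\tag{6.1}$$

*Proof.* Since $u\ge0$, comparison with the rescaled $W$ on each ball shows that $u(\cdot,t)>h/2$ on at least half of that ball. This gives the first inequality.

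By Chebyshev's inequality, the mean of $u(\cdot,t)$ is at most $2\|u_0\|_{L^1}\le h/4$ on at least half of the cubes. On each of these cubes, $u(\cdot,t)$ exceeds its mean by $h/4$ on a set of measure at least $\frac12|B_\rho|$. The scale-invariant Sobolev–Poincaré inequality therefore bounds the integral of $|Du(\cdot,t)|^\gamma$ over the cube from below by $c\,h^\gamma\rho^{N-\gamma}=c\,h^{2\gamma/p}\rho^N$. Summing over these cubes gives the second inequality. ∎

**Part (i).** Put $h_j=2^j$ and $n_j=\lfloor(j^{-2r}h_j^{r_*-r})^{1/N}\rfloor$. For $j\ge j_0$, with $j_0$ large, the sets $\Sigma_j=\Sigma(h_j,n_j)$ are defined, and $|\Sigma_j|$ is comparable to $j^{-2r}h_j^{-r}$. Hence
$$u_0=\sum_{j\ge j_0}h_j\mathbf 1_{\Sigma_j}$$
satisfies $\|u_0\|_{L^r}\le C\sum_jj^{-2}<\infty$. The corresponding solution lies in $L^\infty_tL^r_x$.

The Claim applies for all large $j$. If $pr/2<\gamma<N$, then $h_j^{2\gamma/p}|\Sigma_j|\to\infty$. So on the compact set $[0,1]^N\times[T/2,T]$, the solution is unbounded and $Du\notin L^\gamma$. This range of $\gamma$ is non-empty because $pr/2<N(2-p)/2$. Larger $\gamma$ follow from Hölder's inequality.

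**Part (ii).** Take the initial values $h\mathbf 1_{\Sigma(h,1)}$ with $h\to\infty$. Their $L^{r_*}$ norms are constant. Since $r_*\ge2$, the solutions are also bounded in the energy space. By (6.1), on $[0,1]^N\times[T/2,T]$ we have $\sup u\ge h/2$, and $\int|Du|^\gamma\ge c\,h^{2\gamma/p-r_*}$ for $pr_*/2<\gamma<N$. Both lower bounds tend to infinity, and larger $\gamma$ again follow from Hölder's inequality. ∎
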